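# Detuned resonators and the spectral measure of random triangulations and nonamenable percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider infinite random graphs containing small subgraphs which can be retuned without changing the law of the graph. Retuning dissolves embedded eigenvalues, and we turn this effect into a bound on the atoms of the expected spectral measure. It follows that this measure has a non-trivial continuous part for the uniform infinite planar triangulation, and for supercritical percolation with $p<1$ on every nonamenable Cayley graph.

## 1. Introduction

The expected spectral measure, or density of states, is the most basic spectral characteristic of an infinite random graph. It is often very irregular. Graphs lack unique continuation, so a finite pattern may carry an eigenfunction, and its copies then produce an atom. We refer to the survey [Bo] for background and further literature.

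The atoms can even exhaust the measure of an infinite connected graph, as they do for a Cayley graph of the lamplighter group [GZ]. Bordenave, Sen and Virág [BSV] showed that a continuous part does exist for supercritical percolation on $\mathbb Z^2$ and for unimodular trees with at least two ends. They asked [BSV, Question 1.11] what happens on other nonamenable or hyperbolic graphs and on other planar graphs, naming the uniform infinite planar triangulation (UIPT) of Angel and Schramm. Much more is now known about trees [Sa, BO] and about graphs with randomly attached finite pieces [KP], but to our knowledge these two cases have remained open.

We settle the existence of a continuous part in both. The expected spectral measure of the UIPT has infinitely many atoms, but their total mass is less than one (Theorem 5.1). For bond or site percolation with $p<1$ on any nonamenable Cayley graph, a continuous part is present if and only if $p>p_c$ (Theorem 5.2).

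The idea comes from the work of Exner and Lipovský [EL] on metric graphs with leads. There an eigenvalue stays embedded because of a coincidence between edge lengths, and it dissolves when the lengths are detuned. This is analysed by replacing a part of the graph with an energy-dependent coupling and counting poles. In our setting randomness does the detuning. We attach leads to small subgraphs having $K$ equally likely shapes, and show that moving the leads to a sparser set changes the density of dissolved states by a relative loss of order $1/K$. Sparser sets can use rarer subgraphs with larger $K$, which makes the losses summable. Some states therefore stay dissolved as the density of the leads tends to zero, and this is impossible for a purely atomic measure.

Several ingredients have known relatives. Lemma 3.1 is an infinite-volume form of the fact that a linear system has no more transmission zeros than states [Ro], and its use of shortest paths is close to the path matchings of [BSV]. Lemma 3.2 rests on the Aronszajn–Donoghue argument for rank-one perturbations [Si]. Lemmata 5.1 and 5.2 are pattern estimates in the spirit of [Ke].

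After the preliminaries we prove the general inequality in Section 3. Section 4 describes two examples of tunable subgraphs, and the closing section finds them in the two models.

## 2. Preliminaries

### 2.1. A common setting

We work with a unimodular random network [AL] with vertex set $V$ and root $o$. This is a random rooted, connected, locally finite graph with marks which obeys the mass-transport principle,
$$\mathbb E\sum_{v}F(o,v)=\mathbb E\sum_{v}F(v,o)$$
for every nonnegative isomorphism-invariant $F$. An object is *invariant* if it is a measurable, equivariant function of the network which does not depend on the root. The *density* of an invariant set $U\subset V$ is $\rho(U)=\mathbb P(o\in U)$.

We add independent uniform labels to the vertices whenever convenient. Every invariant locally finite graph then has an invariant maximal independent set: in successive rounds, add each still admissible vertex whose fresh label is smaller than those of its neighbours. By repetition, a graph with degrees smaller than $D$ has an invariant partition into $D$ independent sets.

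The marks determine a locally finite graph $\Gamma$ on $V$, possibly disconnected or with multiple edges. Its adjacency operator $H$ is almost surely essentially self-adjoint on finitely supported functions [Bo, Section 3.2]. Its domain thus consists of all $f\in\ell^2(V)$ for which the pointwise expression $Hf$ lies in $\ell^2(V)$. The expected spectral measure is
$$\mu(\cdot)=\mathbb E\,\langle\delta_o,\mathbf 1_{(\cdot)}(H)\delta_o\rangle .$$
We write $\mathcal A$ for the countable set of its atoms and $c(\mu)=1-\mu(\mathcal A)$ for the mass of its continuous part.

An invariant closed subspace $W\subset\ell^2(V)$ has the von Neumann dimension $\dim W=\mathbb E\langle\delta_o,P_W\delta_o\rangle$. In a finite sum of copies of $\ell^2(V)$ one adds the contributions of the copies. This dimension is monotone, countably additive on orthogonal sums, and zero only for the zero space. For a bounded invariant operator $T$ on $W$,
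$$\dim W=\dim\ker T+\dim\overline{TW}, \tag{1}$$
see [AL, Section 5] and [Lü]. In particular, $\dim\ell^2(U)=\rho(U)$, and $E_\lambda=\ker(H-\lambda)$ has dimension $\mu(\{\lambda\})$.

### 2.2. Effective coupling of a resonator

A *resonator* $x$ consists of

- a finite set $Q_x$ of *inner vertices*;
- a set $B_x$ of one to three mutually adjacent vertices, called *ports*;
- a list of $K\ge2$ *tunings*, each of which is a choice of the edges meeting $Q_x$, all of them lying within $Q_x\cup B_x$.

Let $\phi_x$ be the indicator function of $B_x$. Eliminating the inner vertices in the tuning $\tau$ produces the energy-dependent coupling
$$\Sigma_\tau(z)=H^\tau_{BQ}\,(z-H^\tau_{QQ})^{-1}H^\tau_{QB}$$
on the ports. As a part of the definition we require that
$$\Sigma_{\tau'}(z)-\Sigma_{\tau}(z)=\gamma_{\tau\tau'}(z)\,\phi_x\phi_x^{T},\qquad \gamma_{\tau\tau'}\not\equiv0\quad\text{for }\tau\ne\tau'. \tag{2}$$

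A real number is *exceptional* for $x$ if it is an eigenvalue of some $H^\tau_{QQ}$ or a zero of some $\gamma_{\tau\tau'}$ with $\tau\ne\tau'$. If $|Q_x|\le s$, each $\gamma_{\tau\tau'}$ is a rational function of degree at most $2s$. Hence there are at most $Ks+K(K-1)s=K^2s$ exceptional numbers.

Our graphs are generated in two stages. First one samples a unimodular network, the *frame*. It specifies a family of resonators, all the edges which meet no inner vertex, and any auxiliary marks. The sets $Q_x$ must be disjoint and contain no port of any resonator. Then the tunings are chosen **independently and uniformly**, given the frame.

An *array* is an invariant set $X$ of resonators, determined by the frame, in which the number of members sharing a port is bounded. We identify a resonator with its inner vertex of smallest label, which gives a meaning to $\rho(X)$ and $\ell^2(X)$. The operator
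$$\Phi_X:\ell^2(X)\to\ell^2(V),\qquad \Phi_X\delta_x=\phi_x,$$
is bounded. By $d(x,y)$ we mean the distance in $\Gamma$ between $B_x$ and $B_y$.

### 2.3. Leads and embedded eigenvalues

Let $Y$ be an array, and imagine for each $y\in Y$ a half-line whose endpoint is joined to the ports of $y$. An eigenfunction of $H$, extended by zero, remains an eigenfunction exactly when it belongs to
$$E_\lambda(Y)=\{f\in E_\lambda:\ \Phi_Y^*f=0\}.$$
The remaining states are counted by
$$\mathcal K(Y)=\Big(\bigoplus_{\lambda\in\mathcal A}E_\lambda(Y)\Big)^{\perp},\qquad \kappa(Y)=\dim\mathcal K(Y)=1-\sum_{\lambda\in\mathcal A}\dim E_\lambda(Y).$$
Clearly $\kappa(Y)$ increases with $Y$. Since $\langle H^k\phi_y,f\rangle=\lambda^k\langle\phi_y,f\rangle$ for $f\in E_\lambda$, we have
$$H^k\phi_y\in\mathcal K(Y)\qquad(y\in Y,\ k\ge0). \tag{3}$$
Put $h(\delta)=\sum_{\lambda\in\mathcal A}\min\{\mu(\{\lambda\}),\delta\}$. By dominated convergence, $h(\delta)\to0$ as $\delta\to0$.

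**Lemma 2.1.**

(a) *For every array, $\kappa(Y)\le c(\mu)+h(\rho(Y))$.*

(b) *Let $L$ be a positive integer. If the members of an array $Y'\subset Y$ have their ports in infinite components and are at mutual distances at least $2L$, then $\kappa(Y)\ge L\rho(Y')$.*

*Proof.* Applying (1) to $\Phi_Y^*$ on $E_\lambda$ gives $\dim E_\lambda-\dim E_\lambda(Y)\le\min\{\mu(\{\lambda\}),\rho(Y)\}$. Summation over $\lambda$ proves (a).

For $y\in Y'$, the vector $H^k\phi_y$ is positive at distance exactly $k$ from $B_y$ and vanishes farther away. The vectors with $0\le k<L$ therefore span an $L$-dimensional space. These spaces are mutually orthogonal and lie in $\mathcal K(Y)$ by (3). By mass transport, their sum has dimension $L\rho(Y')$. ∎

## 3. Embedded eigenvalues for graphs with random tunings

### 3.1. A general result

We say that an array $X$ is *$D$-linked* to an array $Y$ if there is a number $R$ such that, almost surely, each $x\in X$ satisfies the following two conditions:

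- some $y\in Y$ has $d(x,y)\le R$;
- at most $D$ members $x'\in X$, including $x$, have $d(x,x')\le2R+1$.

To compare $\kappa(X)$ with $\kappa(Y)$ we introduce, for $\lambda\in\mathcal A$, the sets
$$\begin{aligned}
N_\lambda&=\{x\in X:\ \langle\phi_x,f\rangle\neq0\text{ for some }f\in E_\lambda(Y)\},\\
Z_\lambda&=\{x\in X:\ (H-\lambda)f=\phi_x\text{ and }\Phi_Y^*f=0\text{ for some }f\in\ell^2(V)\}.
\end{aligned}$$
A new lead at $x\in N_\lambda$ dissolves an embedded eigenvalue, while $x\in Z_\lambda$ means that the transmission from $x$ to $Y$ vanishes at the energy $\lambda$. We first count these zeros.

**Lemma 3.1.** *If $X$ is $D$-linked to $Y$, then $\sum_{\lambda\in\mathcal A}\rho(Z_\lambda)\le D\,\kappa(Y)$.*

*Proof.* Partition $X$ invariantly into at most $D$ classes, within each of which the mutual distances exceed $2R+1$. It suffices to show that
$$\sum_{\lambda\in F}\rho(Z_\lambda\cap X')\le\kappa(Y) \tag{4}$$
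for each class $X'$ and each finite $F\subset\mathcal A$.

Consider the closed invariant space of families $(f_\lambda,u_\lambda)_{\lambda\in F}$, with $f_\lambda\in\ell^2(V)$ and $u_\lambda\in\ell^2(X')$, which satisfy
$$(H-\lambda)f_\lambda=\Phi_{X'}u_\lambda,\qquad\Phi_Y^*f_\lambda=0 .$$
Let $T_1$ map such a family to $P_{\mathcal K(Y)}\sum_\lambda f_\lambda$, and let $T_2$ map it to $(u_\lambda)_{\lambda\in F}$. Both maps are bounded. The closure of the range of $T_2$ contains $\bigoplus_\lambda\ell^2(Z_\lambda\cap X')$. In view of (1), inequality (4) follows once we show that $\ker T_1\subset\ker T_2$.

Take an element of $\ker T_1$, and put $g_i=\sum_\lambda\lambda^if_\lambda$ and $\sigma_i=\sum_\lambda\lambda^iu_\lambda$. Then
$$g_0\perp\mathcal K(Y),\qquad \Phi_Y^*g_i=0,\qquad Hg_i=g_{i+1}+\Phi_{X'}\sigma_i .$$
Suppose that some $\sigma_i$ is nonzero, and let $m$ be the least such index. Choose $x\in X'$ with $\sigma_m(x)\neq0$, and $y\in Y$ with $k=d(x,y)\le R$. Iteration gives the pointwise identity
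$$H^{m+k+1}g_0=g_{m+k+1}+\sum_{a=0}^{k}H^a\Phi_{X'}\sigma_{m+k-a}.$$

Pair this identity with $\phi_y$. The left-hand side gives zero by (3), and the first term on the right gives zero too. Since $B_y$ has diameter at most one, every $x'\in X'\setminus\{x\}$ has $d(x',y)>R$ and does not contribute to the sum. The resonator $x$ contributes only for $a=k$. Thus
$$0=\langle\phi_y,H^k\phi_x\rangle\,\sigma_m(x).$$
The first factor counts the shortest paths from $B_x$ to $B_y$ and is positive, a contradiction. Hence all $\sigma_i$ vanish. As a Vandermonde matrix is invertible, so do all $u_\lambda$. ∎

Next we show that each embedded eigenvalue turns into a transmission zero in all the other tunings.

**Lemma 3.2.** *If each member of $X$ has $K$ tunings and at most $s$ inner vertices, then*
$$\sum_{\lambda\in\mathcal A}\rho(N_\lambda)\le\frac1{K-1}\sum_{\lambda\in\mathcal A}\rho(Z_\lambda)+K^2s\,\rho(X).$$

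*Proof.* Suppose that the root represents a resonator $x\in X$. Condition on the frame, which fixes $X$ and $Y$, and on the tunings of all the other resonators. Let $\lambda\in\mathcal A$ be non-exceptional for $x$. Assume that $x\in N_\lambda$ in some tuning $\tau$, and let $f$ be a corresponding eigenfunction.

For $\tau'\neq\tau$, let $f'$ equal $f$ outside $Q_x$ and $(\lambda-H^{\tau'}_{QQ})^{-1}H^{\tau'}_{QB}f$ on $Q_x$. No port lies in $Q_x$, so $\Phi_Y^*f'=0$. By (2),
$$(H^{\tau'}-\lambda)f'=\gamma_{\tau\tau'}(\lambda)\,\langle\phi_x,f\rangle\,\phi_x ,$$
and the coefficient of $\phi_x$ is nonzero. Hence $x\in Z_\lambda$ in the tuning $\tau'$. Moreover, $\phi_x$ lies in the range of the self-adjoint operator $H^{\tau'}-\lambda$ and is orthogonal to its kernel. Hence $x\notin N_\lambda$ in the tuning $\tau'$.

The conditional probability of $x\in N_\lambda$ is therefore at most $1/(K-1)$ times that of $x\in Z_\lambda$. We sum over $\lambda$, bound each of the at most $K^2s$ exceptional terms by one, and take the expectation. ∎

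**Theorem 3.1.** *Let $X$ be $D$-linked to $Y$, and let each member of $X$ have $K$ tunings and at most $s$ inner vertices. Then*
$$\kappa(X)\le\Big(1+\frac D{K-1}\Big)\kappa(Y)+K^2s\,\rho(X).$$

*Proof.* The operator $\Phi_X^*$ maps $E_\lambda(Y)$ into $\ell^2(N_\lambda)$, with kernel $E_\lambda(X\cup Y)$. By (1),
$$\kappa(X)\le\kappa(X\cup Y)\le\kappa(Y)+\sum_{\lambda\in\mathcal A}\rho(N_\lambda),$$
and it remains to apply the two lemmata. ∎

### 3.2. A chain of arrays

Iterating this estimate, we can thin the leads out as much as we like.

**Theorem 3.2.** *Let $X_m,\dots,X_n$ be arrays. For $m\le t<n$, suppose that each member of $X_t$ has $K_t$ tunings and at most $s_t$ inner vertices, and that $X_t$ is $D_t$-linked to $X_{t+1}$. If $\sum_{t=m}^{n-1}D_t/(K_t-1)\le1$, then*
$$c(\mu)\ \ge\ \frac13\,\kappa(X_m)-\sum_{t=m}^{n-1}K_t^2s_t\,\rho(X_t)-h(\rho(X_n)). \tag{5}$$

*Proof.* The product of the factors $1+D_t/(K_t-1)$ is at most $e<3$. Theorem 3.1 thus gives $\kappa(X_m)\le3\kappa(X_n)+3\sum_tK_t^2s_t\rho(X_t)$. Now apply Lemma 2.1(a) to $X_n$. ∎

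## 4. Examples

To use (5) we need resonators whose number of tunings is exponential in their size. We give one family for each model.

### 4.1. A tower of triangles

A triangulation without loops has no cut vertices, so a single port is not available. Nevertheless, condition (2) can be met with three ports.

Take nested triangles $T_0,\dots,T_j$, with the vertices of each numbered $1,2,3$. Join vertex $i$ of $T_{k-1}$ to the two vertices $i'\ne i$ of $T_k$. This divides the $k$-th band into six faces, three with an edge on $T_{k-1}$ and three with an edge on $T_k$. Choose one of these two triples, and put into each of its faces a new vertex joined to the three corners.

The result is a simple triangulation of the disc, which we call a *tower of height $j$*. It has the ports $T_0$, a connected set of $6j$ inner vertices, and $2^j$ tunings. A band is *flipped* by reattaching each of its three new vertices to those three vertices of $T_{k-1}\cup T_k$ to which it was not joined. This exchanges the two choices.

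Let $A$ be the adjacency matrix of a triangle. It describes the edges within each $T_k$ as well as those between $T_{k-1}$ and $T_k$. The new vertices of the $k$-th band, suitably numbered, are coupled to $(T_{k-1},T_k)$ by $(A,I)$ or by $(I,A)$. The problem therefore splits according to the eigenvalues of $A$, which are $\nu=2$ on the constants and $\nu=-1$ on their complement. In each channel the effective coupling is the function $\alpha_0$ obtained from
$$\alpha_j=0,\qquad\alpha_{k-1}=\frac{a_k^2}{z}+\frac{\nu^2(1+1/z)^2}{z-\nu-b_k^2/z-\alpha_k}, \tag{6}$$
where $(a_k,b_k)$ is $(\nu,1)$ or $(1,\nu)$.

For $\nu=-1$ the recursion does not depend on the tuning. For $\nu=2$ we have $\alpha_{k-1}=(a_k^2+4)z^{-1}+O(z^{-2})$ at infinity. Thus $\alpha_{k-1}$ determines $(a_k,b_k)$, and then $\alpha_k$ by (6), so different tunings give different functions $\alpha_0$. This proves (2).

Equally tuned towers do produce finitely supported eigenfunctions. Insert the same tower into seven faces $F$ of an octahedron. The seven vectors $\phi_F$ live on six vertices, so there is a non-trivial relation $\sum_Fc_F\phi_F=0$. If $g$ is an eigenvector of $H_{QQ}$ in the channel $\nu=2$, then $H_{BQ}g$ is a multiple of $\phi$. The combination $\sum_Fc_Fg_F$ of copies of $g$ is hence an eigenfunction, whatever the eighth face contains. We obtain at least $j$ distinct eigenvalues in this way, because the vectors $H_{QQ}^kH_{QB}\phi$ with $0\le k<j$ lie in this channel and are linearly independent.

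### 4.2. A comb in a Cayley graph

Let $G$ be an infinite Cayley graph of degree $\Delta\ge3$, with identity $o$. Fix a geodesic $(v_i)_{|i|\le20j+1}$ with $v_0=o$. For $i=\pm10,\pm20,\dots,\pm20j$ choose a neighbour $w_i$ of $v_i$ off the geodesic. All these vertices form a connected set $Q_j$ of size $44j+3$. We write $\partial Q_j$ for its outer vertex boundary.

Any $b\in\partial Q_j$ can serve as a port. It is adjacent to some $v_a$ or $w_a$, and after reversing the geodesic if necessary we may assume $a\le0$. Let $W$ be obtained from $Q_j$ by deleting an arbitrary subset of $\{w_{10},\dots,w_{20j}\}$. We associate with $(b,W)$ the following percolation pattern.

- In the bond case, an edge meeting $Q_j$ is open exactly when both its ends lie in $W\cup\{b\}$.
- In the site case, a vertex of $Q_j\cup\partial Q_j$ is open exactly when it lies in $W\cup\{b\}$.

The function $(z-\Sigma_W(z))^{-1}$ generates the numbers of closed walks at $b$ in the graph induced by $W\cup\{b\}$. In this graph a vertex $w_i$ with $i>0$, if present, is at distance between $i-a-3$ and $i-a+3$ from $b$. Suppose that two sets $W$ first differ at $w_i$. Closed walks of length $2(i-a+3)$ cannot reach any later $w_{i'}$, so the set containing $w_i$ has strictly more of them. The $4^j$ functions $\Sigma_W$ are thus distinct, which for a single port is condition (2).

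The number of open edges or sites in these patterns takes at most $2j\Delta+1$ values. For $j\ge j_0(\Delta)$ we can therefore retain, for each $b$, exactly $2^j$ patterns of equal probability. These are the tunings of a *comb of type $j$*.

## 5. The two models

### 5.1. The uniform infinite planar triangulation

We consider either class of [AS], that is, triangulations without loops (type II) or simple triangulations (type III). Two known results are used.

**(T1)** The number $\mathcal T_k$ of rooted triangulations of the sphere with $k$ vertices satisfies $\lim\mathcal T_{k+1}/\mathcal T_k=27/2$ or $256/27$, respectively. The uniform such triangulation converges locally in law to the UIPT [AS].

**(T2)** Almost surely, the ball of radius $r$ in the UIPT has $|B(o,r)|=r^{4+o(1)}$ vertices [An].

The exponent in (T2) is the same for the two types. Indeed, type II arises from type III by inserting independent triangulated 2-gons of finite mean size into the edges, with a modification at the root [AS].

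We root the finite triangulations at a uniform vertex. The limit is then unimodular, and its law is that of the UIPT biased by $1/\deg o$. The bias changes neither the almost sure properties nor the null sets of $\mu$.

Colour the vertices black or white by independent fair coins. From now on, a *tower* is a copy of the disc of Section 4.1 with black ports and white inner vertices. Its inner set is a connected component of the white vertices, and its disc is the union of the faces meeting that component. Hence different towers have disjoint inner sets, and no port is an inner vertex. Flips neither create nor destroy towers. They preserve the distances between black vertices, since the ports of a tower are mutually adjacent.

Put $\Lambda=2\cdot28^6$ and $r_j=\Lambda^j$.

**Lemma 5.1.** *Almost surely, for all large $j$, some tower of height $j$ has a port in $B(o,r_j)$.*

*Proof.* We may use the edge-rooted law. Let $\mathcal E_j$ be the event that there is no such tower, although at least $r_j/30$ faces with three black corners meet $B(o,r_j)$. It depends on a bounded neighbourhood of the root.

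Take a coloured triangulation with $k$ vertices in $\mathcal E_j$, and insert a fixed tower of height $j$ into one of these faces. In the result, exactly one tower of height $j$ has a port in $B(o,r_j)$, so the triangulation and the face can be recovered. Counting and (T1) give
$$\mathbb P(\mathcal E_j)\le\frac{30}{r_j}\lim_{k\to\infty}\frac{2^{k+6j}\,\mathcal T_{k+6j}}{2^k\,\mathcal T_k}\le30\cdot2^{-j}.$$
Almost surely, only finitely many $\mathcal E_j$ occur.

On the other hand, choose for each $i$, without looking at the colours, a face containing a vertex at distance $3i$ from $o$. These faces are vertex-disjoint, and each is black with probability $1/8$. By the law of large numbers, at least $r/30$ black faces meet $B(o,r)$ for all large $r$. ∎

**Theorem 5.1.** *The expected spectral measure of the UIPT, of type II or III, has infinitely many atoms and a non-trivial continuous part.*

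*Proof.* Inserting a fixed triangulated disc into the root face is injective, so by (T1) each such disc occurs with positive probability. The octahedra of Section 4.1 then give at least $j$ atoms for every $j$.

Let $\hat\Gamma$ be the coloured UIPT, and fix $\varepsilon>0$ with $\Lambda^{2\varepsilon}\le\sqrt2$. For a given $m$, call a vertex $v$ *good* if

- $r^{4-\varepsilon}\le|B(v,r)|\le r^{4+\varepsilon}$ for all $r\ge r_m$;
- for every $j\ge m$, some tower of height $j$ has a port in $B(v,r_j)$.

By (T2) and Lemma 5.1, the good vertices have density at least $1/2$ when $m$ is large.

For $m\le j\le n$, let $U_j$ be an invariant maximal set of good vertices at mutual distances greater than $5r_j$. Each $u\in U_j$ selects a tower of height $j$ with a port in $B(u,r_j)$, and $X_j$ denotes the set of selected towers. They are at mutual distances at least $2r_j$, so $\rho(X_j)=\rho(U_j)$. The balls $B(u,r_j)$, $u\in U_j$, are disjoint, while the balls $B(u,5r_j)$ cover the good vertices. Mass transport gives
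$$\tfrac12(5r_j)^{-4-\varepsilon}\le\rho(X_j)\le r_j^{-4+\varepsilon}. \tag{7}$$

All these data form the frame. We obtain $\Gamma$ by flipping each band of each tower of height at most $n$ independently with probability $1/2$. The tunings are then independent and uniform given the frame.

The graph $\Gamma$ is again a UIPT. Indeed, the uniform measures on rooted and on vertex-labelled finite triangulations induce the same law on unlabelled maps, with weights inversely proportional to the number of automorphisms. On labelled coloured triangulations the flips are commuting involutions which leave the family of towers unchanged. Random flipping thus preserves the uniform measure. Having a bounded range, it also preserves the law of the local limit.

It remains to check the linking, for which distances may be measured in $\hat\Gamma$. By maximality, each $u\in U_j$ is within $5r_{j+1}$ of $U_{j+1}$, so its tower is within $R=7r_{j+1}$ of $X_{j+1}$. If the towers of $u,u'\in U_j$ are within $2R+1$ of each other, then $B(u',r_j)\subset B(u,15r_{j+1})$. Comparing volumes, we see that $X_j$ is $D_j$-linked to $X_{j+1}$ with
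$$D_j=(15r_{j+1})^{4+\varepsilon}\,r_j^{-4+\varepsilon}\le(15\Lambda)^{4+\varepsilon}\,2^{j/2}.$$

As $K_j=2^j$, Theorem 3.2 applies for large $m$ and all $n>m$. By Lemma 2.1(b), $\kappa(X_m)\ge r_m\rho(X_m)$. We insert (7) into (5) and let $n\to\infty$, obtaining
$$c(\mu)\ \ge\ \frac{5^{-4-\varepsilon}}6\,\Lambda^{-(3+\varepsilon)m}-\sum_{j\ge m}6j\,4^j\Lambda^{-(4-\varepsilon)j}.$$
The ratio of the second term to the first is $O\big(m(4\sqrt2/\Lambda)^m\big)$. The right-hand side is therefore positive for large $m$. ∎

### 5.2. Percolation on nonamenable Cayley graphs

Let $G$ be a Cayley graph, of degree $\Delta$, of a finitely generated nonam, that is, nonamenable, group. Let $\omega$ be Bernoulli bond or site percolation on $G$ with $0<p<1$, closed sites being regarded as isolated vertices. We again use two known results.

**(P1)** At $p=p_c$ all clusters are almost surely finite [BLPS].

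**(P2)** For $p>p_c$ there is a nonempty random subgraph $\omega'\subset\omega$ such that the law of $(\omega,\omega')$ is invariant under the group and the edge-isoperimetric constant of $\omega'$ is almost surely positive [BLS].

Give the vertices independent uniform colours $0,1,2$. We say that there is a comb of type $j\ge j_0$ at $g$ if

- the colour is $2$ at $g$, $1$ on the rest of $gQ_j$, and $0$ on $g\,\partial Q_j$;
- the configuration $\omega$ shows there the translate of a pattern retained in Section 4.2.

The inner set $gQ_j$ is a component in $G$ of the vertices of nonzero colour. Inner sets of different combs are therefore disjoint and non-adjacent, and contain no ports. Retuning neither creates nor destroys combs. Since the tunings of a comb have equal probabilities, retuning all combs independently and uniformly preserves the law of $\omega$. It also preserves the distances between ports and the property of a port to lie in an infinite cluster.

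Write $B_\omega(o,r)$ for the ball in the open subgraph.

**Lemma 5.2.** *There is $C_0=C_0(G,p)$ such that, for all $j\ge j_0$ and $r,N\ge1$,*
$$\mathbb P\big(|B_\omega(o,r)|\ge N\text{ and no comb of type }j\text{ has its port in }B_\omega(o,r)\big)\le C_0^j/N .$$

*Proof.* Call the event $\mathcal E$; it depends on finitely many variables. Below, $C$ denotes constants depending only on $G$ and $p$.

Take a coloured configuration in $\mathcal E$ and a vertex $g\in B_\omega(o,r)$ with $o\notin g(Q_j\cup\partial Q_j)$. There are at least $N-Cj$ such vertices. Follow a shortest open path from $o$ to $g$ up to its first vertex $gb$ in $g\,\partial Q_j$. Overwrite the colours and the pattern so as to create a comb of type $j$ at $g$ with the port $gb$. This changes at most $Cj$ variables and leaves the path from $o$ to $gb$ open. Hence $gb$ belongs to the new ball of radius $r$.

The new comb is attached at one vertex, and nothing has been opened outside it. A vertex outside $gQ_j$ which lies in the new ball therefore lay in the old one. Whether a vertex is a port of type $j$ is decided within distance $Cj$ of it in $G$. Consequently, every port of type $j$ in the new ball is within distance $Cj$ of $g$.

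The new configuration thus determines $g$, and then the old configuration, up to $C^j$ possibilities. The probabilities of the two configurations differ by a factor of at most $C^j$. It follows that $(N-Cj)\,\mathbb P(\mathcal E)\le C^j$, which gives the claim. ∎

The nets of Section 5.1 are of no use here, because doubling the radius of a ball multiplies its volume by too large a factor. Instead we move the leads in short steps, along a branching random walk.

**Theorem 5.2.** *For Bernoulli bond or site percolation with $0<p<1$ on a nonamenable Cayley graph, the expected spectral measure has a non-trivial continuous part if and only if $p>p_c$.*

*Proof.* If $p\le p_c$, all clusters are finite by (P1). Then $\mu$ is a countable mixture of atomic measures.

Let $p>p_c$ and take $\omega'$ from (P2), the colours being independent of $(\omega,\omega')$. Replace $\omega'$ by the empty graph whenever its isoperimetric constant is below a small fixed threshold, chosen so that $\theta=\mathbb P(o\in\omega')>0$. Let $P$ be the symmetric Markov kernel on $\omega'$ which crosses each incident edge with probability $1/(2\Delta)$ and otherwise stays put. By Cheeger's inequality, $\|P\|\le\Delta^{-\beta}$ for a deterministic $\beta>0$. Hence
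$$P^k(u,v)\le\Delta^{-\beta k}. \tag{8}$$
In particular, $|B_\omega(o,r)|\ge\Delta^{\beta r}$ if $o\in\omega'$.

For large integers $t$ put $j_t=\lceil4\log_2t\rceil$. Combs of type $j_t$ have $K_t\in[t^4,2t^4]$ tunings and $s_t=44j_t+3$ inner vertices. By Lemma 5.2 there is an integer $C_1$ such that, with $r_t=C_1j_t$,
$$\mathbb P\big(o\in\omega'\text{ and }B_\omega(o,r_t)\text{ contains no port of type }j_t\big)\le t^{-4}. \tag{9}$$

*Construction of the arrays.* We use integers $m,M$ and a number $\varepsilon\in(0,1)$, to be chosen in this order and independently of $n>m$. Place a particle of level $n$ at each vertex of $\omega'$ independently with probability $\varepsilon2^{-n}$. For $t=n-1,\dots,m$, every particle of level $t+1$ has two children of level $t$, displaced independently by the kernel $P^M$. As $P$ is symmetric, the mean number of level-$t$ particles at each vertex of $\omega'$ is $\varepsilon2^{-t}$.

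Put $R_t=r_t+M+r_{t+1}$ and $S_t=2R_t+2r_t+1$. A particle of level $t$ at $u$ is *regular* if

- $B_\omega(u,r_t)$ contains a port of type $j_t$;
- fewer than $t^2$ other particles of level $t$ lie within $G$-distance $S_t$ of $u$.

A particle is *alive* if it and all its ancestors are regular. Each alive particle of level $t$ selects a comb as in the first condition, and $X_t$ is the set of selected combs. Then $\rho(X_t)\le\theta\varepsilon2^{-t}$.

All these data form the frame, and $\Gamma$ is obtained by retuning the combs. The comb of a particle is within distance $R_t$ of the comb of its parent. If two members of $X_t$ are within $2R_t+1$ of each other, their particles are within $S_t$. Thus $X_t$ is $t^2$-linked to $X_{t+1}$.

*Most particles are alive.* Condition on $\omega$, $\omega'$ and the colours. The expected number of ordered pairs of distinct level-$t$ particles at $(u,v)$ is at most
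$$(\varepsilon2^{-t})^2+\varepsilon2^{-t}\sum_{k\ge1}2^{k-1}P^{2Mk}(u,v).$$
Here the first term accounts for unrelated pairs, and the $k$-th summand for pairs whose last common ancestor has level $t+k$. A ball of radius $S$ in $G$ has at most $\Delta^{S+1}$ vertices. By (8), the mean number, per particle of level $t$, of other such particles within $G$-distance $S$ is therefore at most
$$\psi_t(S)=\varepsilon2^{-t}\Delta^{S+1}+\sum_{k\ge1}2^{k-1}\min\{1,\Delta^{S+1-2\beta Mk}\}. \tag{10}$$

We have $S_t+1\le2M+C_2\log_2t$ with $C_2\ge1$ independent of $M$. Assume that $\beta M\ge C_2$. Splitting the series in (10) at
$$k_0=\Big\lceil\frac{S_t+1}{2\beta M}\Big\rceil\le1+\frac1\beta+\frac12\log_2t,$$
we bound it by $2^{k_0+1}\le2^{2+1/\beta}t^{1/2}$ for $S=S_t$. Since $\Delta^{S_t+1}$ grows only polynomially in $t$, the first term of $\psi_t(S_t)$ is at most one for all $t$, provided $\varepsilon$ is small in terms of $M$.

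By (9) and Markov's inequality, the irregular particles of level $t$ have density at most $C_3t^{-3/2}\theta\varepsilon2^{-t}$, where $C_3$ does not depend on $m,M,\varepsilon,n$. Fix $m$ so large that
$$j_m\ge j_0,\qquad C_3\sum_{t\ge m}t^{-3/2}\le\frac14,\qquad\sum_{t\ge m}\frac{t^2}{t^4-1}\le1 .$$
Let $\delta=\theta\varepsilon2^{-m}$ be the density of all particles of level $m$. A particle of level $t$ has exactly $2^{t-m}$ descendants of level $m$. By mass transport, the alive particles of level $m$ have density at least $3\delta/4$.

*Conclusion.* The sum in (5) is at most $C_4\delta$, where
$$C_4=\sum_{t\ge m}4t^8s_t\,2^{m-t}$$
is finite and independent of $M,\varepsilon,n$. Fix an integer $L\ge12C_4$ and put $S=2L+2r_m$. By (10) we can take $M$ so large, and then $\varepsilon$ so small, that $\psi_m(S)\le1/4$ and the preceding requirements hold.

The alive particles of level $m$ having no other particle of that level within distance $S$ then have density at least $\delta/2$. Their combs are distinct, have their ports in infinite clusters, and are at mutual distances at least $2L$. Lemma 2.1(b) gives $\kappa(X_m)\ge L\delta/2\ge6C_4\delta$, and Theorem 3.2 yields
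$$c(\mu)\ge C_4\delta-h(2^{-n}).$$
Letting $n\to\infty$ we get $c(\mu)>0$. ∎

This theorem also has a consequence for non-random operators. Lehner, Neuhauser and Woess [LNW] showed that the spectral measure of the switch–walk–switch lamplighter walk over $G$, with a lamp group of order $q\ge2$ and uniform switching, coincides up to scaling with $\mu$ for site percolation at $p=1/q$. They deduced that the spectrum is pure point when the clusters are finite. For nonamenable $G$ we obtain the converse: the spectrum is pure point if and only if $1/q\le p_c^{\rm site}(G)$.

Our results concern the expected measure. They do not decide whether its continuous part is absolutely continuous, or whether an individual random operator has continuous spectrum. The method also says nothing at $p=1$, where there is nothing to retune.
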